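\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\jt}{\langle\tau\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\core}{{\rm core}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
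\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}
\newcommand{\curl}{\mathop{\mathrm{curl}}}
\newcommand{\diag}{\mathop{\mathrm{diag}}}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title{A polynomial stability threshold for the three-dimensional Lamb--Oseen vortex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Lamb--Oseen vortex as a solution of the three-dimensional
Navier--Stokes equations at high Reynolds number. The perturbations are
periodic along the axis, with arbitrary period, and need not have any other
symmetry. If their weighted enstrophy is smaller than a fixed negative power
of the Reynolds number, we show that the solution is global and smooth,
remains close to the vortex for all times, and converges to it. The main step
is a bound on the linearized evolution that is uniform in time and polynomial
in the Reynolds number. This gives a viscous and nonlinear counterpart to the
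linear stability results of Gallay and Smets \cite{GS1,GS2}.
\end{abstract}

\section{Introduction}\label{sec1}

The Lamb--Oseen vortex is the basic model of a viscous vortex tube. In two
dimensions it attracts every flow with integrable vorticity \cite{GW}, and its
local stability improves as the Reynolds number grows \cite{Ga}. In three
dimensions the core carries weakly damped waves, and vortex stretching causes
large transient growth \cite{AB}. Computations show no unstable mode
\cite{FSJ}. This leaves open the question of how small a perturbation must be,
in terms of the Reynolds number, for the vortex to keep its shape.

The inviscid theory goes back to Kelvin \cite{Ke}, who described the waves, and
to Rayleigh \cite{Ra}, who treated axisymmetric perturbations. Howard and Gupta
\cite{HG} excluded instability in those Fourier sectors where a local
Richardson number exceeds $1/4$ everywhere. For a Gaussian core this never
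happens in a non-axisymmetric sector. Spectral stability in all sectors was
proved by Gallay and Smets \cite{GS1}, who then showed in \cite{GS2} that the
linearized Euler group grows subexponentially in the energy space. Linear
dispersive estimates for axisymmetric perturbations of other columns were
recently obtained in \cite{MRZ}. All these results are linear, and Arnold's
variational method is known to fail in three dimensions \cite{Ro}.

For viscous fluids, Gallay and Maekawa \cite{GM} proved the three-dimensional
stability of Burgers vortices. Bedrossian, Germain and Harrop-Griffiths
\cite{BGH} constructed global solutions near the Oseen vortex column, in
$\R^3$ and in $\R^2\times\T$, and Vila \cite{Vi} treated large helical
perturbations. These theorems hold at any fixed Reynolds number $\nu^{-1}$, but
they do not quantify the limit $\nu\to0$. In that limit the energy method
allows an amplification by $\exp(C\nu^{-1}|\log\nu|)$. For parallel shear flows
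one expects instead a \emph{transition threshold} that is a power of $\nu$
\cite{TTRD}, and this is known for the three-dimensional Couette flow
\cite{BGM,WZ}. Our aim is to prove that the Lamb--Oseen vortex has the same
property. To our knowledge, this is the first result of its kind for a vortex
column under general three-dimensional perturbations.

To state it, we fix $k_0>0$, let $\T$ be the circle of length $2\pi/k_0$, and
consider the equations
\begin{equation}\label{eq:NS}
 \partial_{\mathsf t}\mathsf u+(\mathsf u\cdot\nabla)\mathsf u+\nabla\mathsf p
 =\nu\Delta\mathsf u,\qquad \div\mathsf u=0,\qquad (x,z)\in\R^2\times\T .
\end{equation}
In cylindrical coordinates the vortex profile is $U=r\Omega(r)e_\theta$, with
angular velocity and vorticity
\begin{equation}\label{eq:LO}
 \Omega(r)=\frac{1-e^{-r^2}}{r^2},\qquad W(r)=r\Omega'+2\Omega=2e^{-r^2}.
\end{equation}
We look for solutions of the form
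\[
 \mathsf u(x,z,\mathsf t)=\ell^{-1}(U+u)(y,z,t),\qquad y=x/\ell,\qquad
 \ell=\sqrt{1+4\nu\mathsf t}=e^{2\nu t}.
\]
The choice $u=0$ gives the Lamb--Oseen vortex of circulation $2\pi$. From now
on $r=|y|$, and $\div,\curl,\Delta$ are formed with
$\nabla=(\nabla_y,\partial_3)$, where $\partial_3=\ell\partial_z$. Then
\eqref{eq:NS} becomes
\begin{equation}\label{eq:pert}
 \partial_tu+\Omega\partial_\theta u+\sC u+\nabla p
 =\nu(\Delta+2r\partial_r+2)u+f,\qquad\div u=0,
\end{equation}
with $f=u\times\omega$ and $\omega=\curl u$. Here $\partial_\theta$ acts on the
cylindrical components, and $\sC u=-2\Omega u_\theta e_r+Wu_re_\theta$.

As in the planar theory we use the space $Y=L^2(e^{r^2}\dd y\dd z)$. A field
$\omega\in Y$ is \emph{admissible} if it is divergence-free and has zero
integral. The latter condition only normalizes the circulation. An admissible
field is the curl of a unique divergence-free $u\in L^2$.

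\begin{thm}\label{thm:main}
For every $k_0>0$ there exist $N\ge1$ and $\nu_0>0$ with the following
property. If $0<\nu\le\nu_0$, and if the initial vorticity perturbation
$\omega_0$ is admissible with $\|\omega_0\|_Y\le\nu^{2N}$, then the
corresponding solution of \eqref{eq:NS} is global, is smooth for positive
times, and satisfies
\begin{equation}\label{eq:main}
 \|\omega(t)\|_Y\le\nu^{-N}e^{-\nu t}\|\omega_0\|_Y\qquad\text{for all }t\ge0.
\end{equation}
For the linearized equation, \eqref{eq:main} holds for every admissible
$\omega_0$.
\end{thm}

\begin{rem}
In the original variables $e^{-\nu t}=(1+4\nu\mathsf t)^{-1/4}$. No force is
applied to maintain the vortex. Some negative power of $\nu$ is needed in
\eqref{eq:main}. Indeed, a vertical velocity independent of $z$ is a passive
scalar, and differential rotation makes its gradient grow linearly up to times
of order $\nu^{-1/3}$.
\end{rem}

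\begin{rem}
Our argument is by contradiction and gives no value for $N$, which may depend
on the period. The optimal exponent, the case of $\R^3$, and the nonlinear
problem for $\nu=0$ are not settled here.
\end{rem}

The main obstacle is that Kelvin waves are damped only at a rate of order
$\nu$, which is also the rate at which the vortex spreads. Freezing the
coefficients, or comparing with the Euler equations, produces much larger
errors. We control these waves through the conservation of wave action
\cite{AM}, whose error terms are only of size $\nu$. The action changes sign at
a critical layer. Where the Richardson number is large, we cross the layer with
a viscous version of the multiplier of \cite{HG}. Elsewhere we show that the
layer absorbs action. This uses the argument of Miles \cite{Mi} together with
the monotonicity of the Richardson number, whose role was discovered in
\cite{GS1}. To make that inviscid information uniform in $\nu$, we work in
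spaces whose order depends on the sign of the radial frequency. This idea comes
from microlocal analysis \cite{FS,DZ}.

The paper is organized as follows. Section~\ref{sec2} reduces
Theorem~\ref{thm:main} to a space-time estimate in one Fourier sector. In
Section~\ref{sec3} we show that the solution outside the core is controlled by
the solution inside, and we dispose of the frequencies at which no wave is
trapped. The remaining frequencies are treated in Section~\ref{sec4}. The sign
of the flux at a critical layer is computed in the Appendix.

\section{Main steps of the proof}\label{sec2}

We first regard \eqref{eq:pert} as a linear equation with a given
divergence-free force $f$, such that $g=\curl f$ is admissible, and with
$u(0)=0$. Let $Y^n$ be the space of functions whose derivatives in $(y,z)$ up
to order $n$ lie in $Y$, and set $\nn{v}_E=\|e^{\nu t}v\|_{L^2(\R_+,E)}$. We
write $A\preceq B$ if $A\le\nu^{-N}B$ for some $N$ and all small $\nu$. All
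constants may depend on $k_0$. The Biot--Savart law gives, uniformly in $t$,
\begin{equation}\label{eq:BS}
 \|u\|_{H^n}+\|\nabla u\|_{H^n}\lesssim\|\omega\|_{Y^n}.
\end{equation}

\subsection{Fourier decomposition}

The linear equation preserves the fields whose cylindrical components are
proportional to $e^{im\theta+ik_*z}$. In such a sector $\partial_3=ik$, where
$k=k(t)=k_*e^{2\nu t}$. If $k\neq0$, the pressure is
\begin{equation}\label{eq:p}
 p=2(k^2-\Delta_y)^{-1}\div(u\cdot\nabla U),\qquad\text{so}\quad
 \|kp\|_{L^2}\lesssim\|u'\|_{L^2}+|k|\,\|u''\|_{H^{-1}}\quad\text{if }u=u'+u''.
\end{equation}
If $m\ne0$, we localize divergence-free fields as in \cite[Lemma~5.1]{GS2}, by
\begin{equation}\label{eq:T}
 T_\zeta u=\zeta u+\frac{ir}{m}\,\zeta'u_re_\theta,\qquad\zeta=\zeta(r).
\end{equation}
We denote by $u^{\ne}$ the sum of all modes of $u$ with $mk\ne0$.

\subsection{Estimates for the vorticity}

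\begin{lem}\label{lem:vort}
For every $n\ge0$,
\[
 \sup_{t\ge0}e^{\nu t}\|\omega(t)\|_{Y^n}+\nn{\nabla\omega}_{Y^n}
 \preceq\nn{g}_{Y^n}+\nn{u^{\ne}}_{L^2}.
\]
\end{lem}

\begin{proof}
The operator $\cL=\Delta_y+2r\partial_r+4$ is self-adjoint and nonpositive in
$Y$, and $\cL\le-2$ on functions of zero mean in $y$ \cite{GW}. Also
$\|(1+r)v\|_Y^2\lesssim\|\nabla_yv\|_Y^2=\langle(4-\cL)v,v\rangle_Y$. Put
$\mathsf D=\partial_t+\Omega\partial_\theta-\nu(\cL-k^2)$. As in
\cite{GM,BGH}, the vorticity equation has a triangular structure:
\begin{align*}
 \mathsf D\omega_z&=ikWu_z-W'u_r+g_z,\\
 (\mathsf D+2\nu)(r\omega_r)&=2i\nu k\omega_z+ikrWu_r+rg_r,\\
 \mathsf D\omega&=\Omega'\,(r\omega_r)\,e_\theta+ikWu-W'u_re_z+g.
\end{align*}
We perform energy estimates in $Y$, in this order. For $k\ne0$ we have
$k^2\ge8$ after a time $C/\nu$, and we obtain
$\nn{\omega}_Y\preceq\nn g_Y+\nn u_{L^2}$. For $k=0$ the velocity drops out,
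because $\langle W'u_r,\omega_z\rangle_Y=-4\int(y\cdot u)\omega_z=0$ for real
planar flows. The spectral gap then gives $\nn\omega_Y\preceq\nn g_Y$.

Now let $m=0$ and $k\ne0$, and set $\rho=2\Omega/W=\int_0^1e^{ar^2}\dd a$. The
pressure and the matrix $\sC$ do not contribute to the evolution of
$E=\int(|u_r|^2+\rho|u_\theta|^2+|u_z|^2)\dd y$. Since $0\le\rho'/\rho\le2r$,
the operator $\Delta_y+2r\partial_r$ is dissipative in $L^2(\rho\dd y)$.
Moreover $f_\theta=ig_r/k$. Hence $E'\le\nu(4-2k^2)E+CE^{1/2}\|g\|_Y$, and
$\nn u_{L^2}\preceq\nn g_Y$ for these modes.

We have thus bounded $\nn\omega_Y$. Differentiating the equation and using
\eqref{eq:BS}, we get
\[
 \frac{\rm d}{{\rm d}t}\|\omega\|_{Y^n}^2+\nu\|\nabla\omega\|_{Y^n}^2
 \le C\|\omega\|_{Y^n}^2+\|g\|_{Y^n}^2 .
\]
We conclude by interpolating $\|\omega\|_{Y^n}$ between
$\|\nabla\omega\|_{Y^n}$ and $\|\omega\|_Y$.
\end{proof}

\subsection{Uniform space-time estimates}

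By complex conjugation and reflection in $z$, it remains to study the modes
with $m\ge1$ and $k_*\ge k_0$. The following result is proved in
Sections~\ref{sec3} and \ref{sec4}. The force in it need not be
divergence-free.

\begin{prop}\label{prop:main}
There is an integer $N$ such that, if $\nu\le1/N$, $m\ge1$ and $k_*\ge k_0$,
every solution $(u,p)$ of \eqref{eq:pert} in the sector $(m,k_*)$ that vanishes
for $t\le0$ and for $r\ge\nu^{-1/100}$ satisfies
\[
 \nn u_{L^2(\R^2)}\le\nu^{-N}\nn f_{H^N(\R^2)}.
\]
\end{prop}

\noindent{\bf End of the proof of Theorem~\ref{thm:main}.}
Let $n=\max(N,2)$ and $R=\nu^{-1/100}$. Choose $\zeta$ equal to $1$ for
$r\le R/2$ and to $0$ for $r\ge R$. In each sector with $mk\neq0$, the pair
$(T_\zeta u,\zeta p)$ solves \eqref{eq:pert} with force $T_\zeta f+f_1$. Here
$f_1$ is a combination of $u$, $p$ and their first derivatives, supported in
$R/2\le r\le R$. The kernel of $(k^2-\Delta_y)^{-1}$ decays exponentially, so
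$\|f_1\|_{H^n}\lesssim e^{-k_0R/4}\|\nabla\omega\|_{Y^n}$. We apply
Proposition~\ref{prop:main}, sum over the sectors, and use
Lemma~\ref{lem:vort}. The exponentially small terms are absorbed, and
\begin{equation}\label{eq:lin}
 \sup_{t\ge0}e^{\nu t}\|\omega(t)\|_{Y^n}+\nn{\nabla\omega}_{Y^n}\preceq\nn g_{Y^n}.
\end{equation}
These norms are finite a priori, because $\nu k(t)^2\to\infty$ when $k_*\ne0$.

We turn to the nonlinear problem. If $\|\omega_0\|_Y$ is below a suitable power
of $\nu$, the usual energy estimates and parabolic smoothing give a solution on
$[0,2]$. It satisfies $\|\omega(t)\|_Y\lesssim\|\omega_0\|_Y$ there, and
$\|\omega(t)\|_{Y^{n+1}}\preceq\|\omega_0\|_Y$ on $[1,2]$. For $T$ less than
the maximal time of existence, set
\[
 E(T)=\sup_{1\le t\le T}e^{\nu t}\|\omega\|_{Y^n}
 +\|e^{\nu t}\nabla\omega\|_{L^2((1,T),Y^n)}.
\]
By \eqref{eq:BS},
$\|\curl(u\times\omega)\|_{Y^n}\lesssim\|\omega\|_{Y^n}\|\nabla\omega\|_{Y^n}$.
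We multiply $u$ by a function that rises from $0$ to $1$ on $[1,2]$, switch off
the force after time $T$, and apply \eqref{eq:lin}. This gives
$E(T)\le\nu^{-N'}(\|\omega_0\|_Y+E(T)^2)$ for some $N'$. A continuity argument
yields global existence and \eqref{eq:main}, with a larger $N$. In the linear
case the quadratic term is absent. \hfill$\Box$

\section{Estimates outside the vortex core}\label{sec3}

\subsection{Localization in time and phase velocity}\label{sec31}

Suppose that Proposition~\ref{prop:main} is false. Then there are solutions,
along a sequence $\nu\to0$, with $\nn u_{L^2}=1$ and with $\nn f_{H^n}$
\emph{negligible} for every $n$, by which we mean $O(\nu^j)$ for all $j$. We
may assume that either $m$ is fixed or $m\to\infty$. We shall prove that $u$ is
negligible. \emph{From now on, inequalities hold for small $\nu$ and up to
negligible terms, and all norms include an $L^2$ norm in time.} We write
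$\|\cdot\|$ for the norm of $L^2(\R\times\R^2)$.

Let $\Lambda=|\log\nu|^{1/2}$. We multiply $u,p,f$ by
$\exp(\nu t-\nu\int_0^t\Lambda e^{-k^2/\Lambda})$. The second term in the
exponent is $O(\Lambda\log\Lambda)$, so that now $\nu\le\|u\|\le1$. We
introduce the angular phase velocity $c=\frac im\partial_t$, which we also view
as the Fourier variable dual to $t$, and we set $s=m(\Omega-c)$. The equation
reads
\begin{equation}\label{eq:u}
 (is+\lambda)u+\sC u+\nabla p=\nu(\Delta_y+2r\partial_r)u+f,\qquad
 \lambda=\nu(k^2-3+\Lambda e^{-k^2/\Lambda})\approx\nu(k^2+\Lambda).
\end{equation}
The purpose of this change is that $\nu=o(\lambda)$.

In the energy identity the only production term is bounded by
$\int r|\Omega'||u|^2$, and
\begin{equation}\label{eq:ang}
 r|\Omega'|\le2\min(1,r^{-2}),\qquad|\nabla_yu|\ge(m-1)|u|/r .
\end{equation}
We may therefore assume that $\nu m^2\le C$. Likewise $u$ decays at unit rate
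once $\nu k^2$ is large, so after a cutoff in time we may assume that
$\nu k^2\le C$ on its support. By parabolic regularity, $u$, $\partial_tu$ and
$p$ are bounded in each $H^n$ by a power of $\nu^{-1}$.

A \emph{box} is the product of a time interval of length at most $1/\nu$ and an
interval of values of $c$. A \emph{cutoff} is an operator
$\Pi=\psi(c)\chi(t)$ supported inside a box. We require that
$0\le\chi,\psi\le1$, that $\chi$ vary on the scale $1/\nu$, and that $\psi$
vary on a scale $\gtrsim\nu^{1/2}$. Both are built from profiles satisfying
$|\chi_0^{(j)}|\le C_{j,\epsilon}\chi_0^{1-\epsilon}$ for all $j$ and
$\epsilon>0$, as the usual ones based on $e^{-1/x}$ do. We write
$\Pi\prec\Pi'$ if the symbol of $\Pi'$ equals $1$ near the support of that of
$\Pi$. When working in a box, we redefine $k(t)$ outside it so that
$k\approx\bar k$ on $\R$, $|\partial_t^j\log k|\le C_j\nu^j$, and $k=\bar k$
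outside an interval of length $O(1/\nu)$. In estimates we do not distinguish
$k$ and $\lambda$ from their values at $\bar k$.

\begin{lem}\label{lem:comm}
Let $a(t)$ be operators between Hilbert spaces with $\|a^{(j)}\|\le C_j\nu^j$,
and let $v$ be bounded by a power of $\nu^{-1}$. Then
\[
 m\|[\Pi,a]v\|+\|[\Pi,\partial_t]v\|\le\nu^{9/20}\|\Pi v\|.
\]
If $\psi$ is independent of $\nu$ and $\Pi\prec\Pi'$, the left-hand side is
also $O(\nu)\|\Pi'v\|$.
\end{lem}

\begin{proof}
By Taylor's formula, $[\Pi,a]$ has the asymptotic expansion
$\sum_{j\ge1}\frac1{j!}(i/m)^ja^{(j)}\psi^{(j)}(c)\chi$. Also
$[\Pi,\partial_t]=-\psi(c)\chi'$. This gives the second claim. For any
$\epsilon$ and $n$ we have
$|\psi^{(j)}|\lesssim\nu^{-j/2}(\nu^{-\epsilon}\psi+\nu^n)$, which gives the
first claim for $[\Pi,a]$. Finally $\chi'=b\chi+O(\nu^n)$, where
$b=\chi\chi'/(\chi^2+\nu^{2n})$ satisfies
$|b^{(j)}|\lesssim\nu^{(1-\epsilon)(j+1)}$. We commute $b$ with $\psi$ by the
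same expansion.
\end{proof}

To preserve incompressibility, we let functions of $c$ act on the component
$u_z$ through conjugation by $k$. Thus
$\Pi u=(\Pi u_r,\Pi u_\theta,k^{-1}\Pi ku_z)$. This field solves \eqref{eq:u}
with pressure $\Pi p$ and, up to negligible terms, with force
\begin{equation}\label{eq:fPi}
 f_\Pi=ik^{-1}[k^2,\Pi]p\,e_z+\bigl(\text{commutators of $\Pi$ with
 $\partial_t$, $\lambda$, $\partial_t\log k$, applied to $u$}\bigr).
\end{equation}

As a first application, let $\psi$ be supported in $c\ge9$ or in $c\le-9$, and
test the equation with $\Pi u$. By \eqref{eq:p}, $\|f_\Pi\|=o(\|\Pi u\|)$. The
real part gives $\nu\|\nabla\Pi u\|^2\lesssim\|\Pi u\|^2$, hence
$\nu\|r\partial_r\Pi u\|=o(\|\Pi u\|)$. The imaginary part then gives
$8\|\Pi u\|^2\le(2+o(1))\|\Pi u\|^2$. So $u$ is negligible for $|c|\ge10$, and
all boxes will lie in $|c|\le20$.

\subsection{The reduced system}\label{sec32}

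We use the quantities
\[
 \kappa=\Bigl(k^2+\frac{m^2}{r^2}\Bigr)^{1/2},\quad h=\frac1{r\kappa},\quad
 \alpha=mh,\quad\beta=\frac k\kappa,\quad S=\frac{m|\Omega'|}\kappa,\quad
 \gamma=h+\frac\beta{mr^2},
\]
and the unit vectors $e_n=\alpha e_\theta+\beta e_z$,
$e_b=\beta e_\theta-\alpha e_z$. Both $h$ and $\gamma$ decrease with $r$, and
we write $h_R,\gamma_R$ for their values at $r=R$. Incompressibility means that
$u_n=i\kappa^{-1}\partial_r^*u_r$, where $\partial_r^*=\partial_r+1/r$. The
operator $Qv=v_r+i\partial_r(\kappa^{-1}v_n)$ annihilates gradients, and
$Qu=\cH u_r$ with $\cH=1-\partial_r\kappa^{-2}\partial_r^*$. For constant $k$ a
direct computation gives
\begin{equation}\label{eq:red}
 Q(isu+\sC u)=is\cH u_r-2\Omega\beta u_b+imr(h^2W)'u_r,\qquad
 (isu+\sC u)_b=isu_b+\beta Wu_r .
\end{equation}
This resembles a stratified shear flow, and we symmetrize it in the spirit of
\cite{BCD}. Exact symmetrization would require a Gaussian weight, which is too
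large for the viscous coupling. We define instead $\sigma>0$ by
\begin{equation}\label{eq:sigma}
 \frac{2\Omega}\sigma-W\sigma=\frac S2,\qquad\text{that is,}\qquad
 \frac1\sigma=\frac S{8\Omega}\Bigl(1+\sqrt{1+32\,\Omega W/S^2}\Bigr).
\end{equation}
Since $S=\alpha(2\Omega-W)$, we have $1\lesssim\sigma\lesssim1/\alpha$. The
derivatives of $\log\sigma$ with respect to $\log r$ and $\log k$ are bounded
for $r\le1$. For $r\ge1$ they are $O(k^\epsilon)$ for every $\epsilon>0$,
because $\Omega W/S^2\lesssim k^2r^4e^{-r^2}$ there.

The vector $V=(u_r,\sigma u_b)$ satisfies $\cP V=(Qf,\sigma f_b)$, where
\begin{equation}\label{eq:P}
\begin{gathered}
 \cP=\Bigl(is+\lambda-\nu\bigl(\partial_r^2-\tfrac{m^2}{r^2}+2r\partial_r\bigr)\Bigr)\cE
 +\cB+\nu\cK,\\
 \cE=\begin{pmatrix}\cH&0\\0&1\end{pmatrix},\qquad
 \cB=\begin{pmatrix}imr(h^2W)'&-2\Omega\beta/\sigma\\\beta W\sigma&0\end{pmatrix},
\end{gathered}
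\end{equation}
and $\cK$ is a differential operator in $r$ described below.

We study $\cP$ on $r\ge R$, where $R$ is bounded as $\nu\to0$ and
$mR\gtrsim1$. Constants depend on the latter lower bound, but not otherwise on
$R$. We extend the coefficients to $r\in\R$ by evaluating them at a smooth
function $\tilde r\approx R+|r|$, equal to $r$ for $r\ge R/2$, with
$|\tilde r^{(j)}|\lesssim\tilde r^{1-j}$. There are two exceptions: the drift
$r\partial_r$ is left unchanged, and $s$ is extended so that
$s'=m\Omega'(\tilde r)$. We then drop the tilde.

Let $\eta$ be dual to $r$, and put $\tau=\eta/\kappa$, $\jt=(1+\tau^2)^{1/2}$
and $\xi=\kappa\jt$. The metric ${\rm d}r^2/r^2+{\rm d}\eta^2/\xi^2$ is slowly
varying. It is uniformly temperate because $k\gtrsim1$ and $mR\gtrsim1$, and
its Planck function is $h/\jt\le1$. We use the associated Weyl calculus and
Sobolev spaces $H(\varpi)$, see \cite[Sections~18.4--18.6]{Ho} and
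\cite[Chapter~2]{Le}. Thus a symbol of weight $\varpi$ defines a bounded map
$H(\varpi\varpi')\to H(\varpi')$, and each further term in the composition
formula gains a factor $h/\jt$. For unknowns and right-hand sides we set
\[
 \|V\|_\varpi=\|V_1\|_{H(\varpi\jt)}+\|V_2\|_{H(\varpi)},\qquad
 \|G\|^*_\varpi=\|G_1\|_{H(\varpi/\jt)}+\|G_2\|_{H(\varpi)}.
\]
The \emph{normalized symbol} of a matrix operator is its symbol multiplied on
both sides by $\diag(\jt^{-1},1)$. We say that the operator has \emph{order}
$\varpi$ if its normalized symbol has weight $\varpi$. For instance $\cE$ has
order $1$.

\begin{lem}\label{lem:orders}
The operator $\cB$ has order $\gamma S/(h\jt)$, its diagonal part has order
$\gamma S/\jt^2$, and $\cK$ has order $\xi/r+\xi k^{1/2}$. The same holds for
their derivatives in $\log k$.
\end{lem}

\begin{proof}
We have $\gamma S/h=S+\beta|\Omega'|/r$. The off-diagonal entries of $\cB$ are
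$-\frac\beta4\bigl(S\pm\sqrt{S^2+32\Omega W}\bigr)$, and the diagonal entry is
$ih\alpha(rW'-2\beta^2W)$. Since $W$ decays like a Gaussian, the first two
claims follow.

In cylindrical components the vector Laplacian is the scalar one, plus
$-r^{-2}(u_r+2imu_\theta)e_r-r^{-2}(u_\theta-2imu_r)e_\theta$. Moreover
$re_n'=-\alpha\beta e_b$ and $re_b'=\alpha\beta e_n$. So in the frame
$(e_r,e_n,e_b)$, the operator $\Delta_y$ differs from $\partial_r^2-m^2/r^2$ by
a matrix of weight $\xi/r$. The entries that send $u_r,u_n$ to the direction
$e_b$ contain a factor $\alpha$, which compensates $\sigma$. The same factor
arises when $\partial_t$ or $r\partial_r$ falls on the frame. The other terms
in $\cK$ come from commuting $Q$ and $\sigma$ with
$\nu^{-1}\partial_t-\partial_r^2+m^2/r^2-2r\partial_r$. Those involving $Q$
have order $\xi/r+1$. Those involving $\sigma$ have order $\xi/r+\xi k^{1/2}$,
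by the bounds on $\log\sigma$.
\end{proof}

\subsection{Mixing and elliptic estimates}\label{sec33}

Differential rotation increases $\tau$ at speed $S$, so we use weights that
decrease with $\tau$. Given $a_+\ge1/2$ and $a_-\ge3/2$, let $a$ be smooth and
monotone, equal to $a_-$ for $\tau\le0$ and to $a_+$ for $\tau\ge1$. For
$j\in\R$ set
\begin{equation}\label{eq:M}
 M=r^j\exp\Bigl(-\int_0^\tau\frac{a(x)}{\langle x\rangle}\dd x\Bigr),\qquad
 D=\frac S\jt+\lambda+\nu\xi^2 .
\end{equation}
Then $M\approx r^j\jt^{\mp a_\pm}$ for $\pm\tau\ge0$.

\begin{prop}\label{prop:mix}
For any such weight, and any smooth and decaying $V$,
\begin{equation}\label{eq:mix}
 \|V\|_{MD^{1/2}}\lesssim\|\cP V\|^*_{MD^{-1/2}}+\|V\|_{M(\gamma D/\jt)^{1/2}}.
\end{equation}
The last term can be omitted if $\gamma_R$ is small enough. The same statements
hold, without integration in time, when $\nu=0$ and $k$, $c\in\R$, $\lambda>0$
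are constants.
\end{prop}

\begin{proof}
Let $A$ be the Weyl quantization of $\diag(M^2\jt^{-2},M^2)$. We compute
$\Re\langle\cP V,A\cE V\rangle$ in $L^2(\dd t\dd r)$. The term $im\Omega$ gives
$\frac12\cE^*\,i[A,m\Omega]\,\cE$. This commutator involves only derivatives of
$\Omega$, and its principal symbol is $-S\partial_\tau A$. The principal symbol
of $A\cE$ is the scalar $M^2$, so to leading order only the symmetric part of
$\cB$ contributes, and it is given by \eqref{eq:sigma}. The normalized
principal symbol of our quadratic form is therefore
\[
 \frac{SM^2}\jt\begin{pmatrix}a+\tau/\jt&-\beta/4\\-\beta/4&a\end{pmatrix}
 +M^2\Bigl(\lambda+\nu\eta^2+\nu\frac{m^2}{r^2}\Bigr)\gtrsim M^2D,
\]
since the matrix is bounded below by $1/4$.

By Lemma~\ref{lem:orders}, the remainders of the calculus, the diagonal part of
$\cB$, and the terms of order $\nu\xi/r$ contribute errors of order
$M^2\gamma D/\jt$. The time derivative, the drift and the rest of $\cK$
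contribute errors of order $M^2\nu\xi k^{1/2}$. This is $o(M^2D)$, because
$k=o(k^2+\Lambda)$. G\aa rding's inequality now gives \eqref{eq:mix}.
\end{proof}

For $R/2\le r\le\nu^{-1/100}$ we have $m|\Omega'|\gtrsim\nu^{3/100}$. Hence
\begin{equation}\label{eq:enh}
 D\ge\frac{m|\Omega'|}\xi+\nu\xi^2\ge(\nu m^2\Omega'^2)^{1/3}\ge\nu^{2/5}.
\end{equation}
Since $|s|\lesssim m$ in a box, Lemma~\ref{lem:comm} bounds $[\cP,\Pi]V$ as it
would an operator of order $\nu^{9/20}(1+D)$ applied to $\Pi V$. By
\eqref{eq:enh}, this order is $O(\nu^{1/20}D)$ on the support of our solution.
Such commutators can thus be absorbed in \eqref{eq:mix}.

We call a box \emph{elliptic at $R$} if
$|s|+\nu m^2/r^2\gtrsim mR|\Omega'(R)|$ in that box, for all $r$ in
$A_R=[R/2,4R]$. On $A_R$ the quantities $r^{\pm1},\kappa,\sigma,S^{-1}$ are
bounded by powers of $h_R^{-1}$. So the Sobolev norms of $\Pi u$ and $\Pi V$
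are comparable there, up to such powers and one derivative.

\begin{lem}\label{lem:ell}
Let $\Pi$ be a cutoff in a box that is elliptic at $R$. Assume that $\gamma_R$
is small, or that $m,\bar k,1/R$ are bounded. Then, for every $n$,
\[
 \|\Pi u\|_{H^n(R\le r\le2R)}\le C_nh_R^n\|\Pi u\|_{H^{-2}(A_R)}.
\]
\end{lem}

\begin{proof}
We add $\nu^2{\rm d}t^2+\nu^{-1}m^2{\rm d}c^2$ to the metric, so that the
Planck function becomes $\nu^{1/2}+h/\jt$. Let
$e=|s|+mR|\Omega'(R)|+\lambda+\nu\xi^2$. On $A_R$ we have
$S/h\approx mR|\Omega'(R)|$ and $e\gtrsim D\ge\nu^{2/5}$. Thus $e$ is a weight
there, and $\cP$ has order $e$. Its normalized symbol is the scalar
$is+\lambda+\nu(\eta^2+m^2/r^2)$, which has modulus $\approx e$ in the box,
plus an error $O(\gamma/\jt+o(1))\,e$. So $\cP$ is elliptic, for all $\tau$ in
the first case and for large $|\tau|$ in the second.

A microlocal parametrix, together with the bound on $[\cP,\Pi]$, gives
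\[
 \|\zeta\Pi V\|_{\jt^n}\le C_nh_R^n\|\tilde\zeta\Pi V\|_{\jt^{-n}}
 +C_n\nu^{1/20}\|\tilde\zeta\Pi V\|_{\jt^n}
\]
for nested cutoff functions $\zeta,\tilde\zeta$ supported in $A_R$. Iteration
makes the last term negligible. Since $n$ is arbitrary, the lemma follows.
\end{proof}

Let $\zeta_R(r)=\zeta_1(r/R)$ be smooth and nondecreasing, equal to $0$ for
$r\le R$ and to $1$ for $r\ge2R$. Let $M_*$ be the weight \eqref{eq:M} with
$j=2$, $a_+=1/2$, $a_-=3$. Then
$M_*D^{1/2}\gtrsim r^2(S^{1/2}\jt^{-1}+\nu^{1/2}\kappa)$ and
$\lambda\lesssim\nu^{1/2}\kappa$. Hence, for some fixed $n_0$,
\begin{equation}\label{eq:conv}
 k\|\zeta_R\Pi u\|_{H^{-1}}+\lambda\|\zeta_R\Pi u\|\lesssim
 h_R^{-n_0}\bigl(\|\zeta_R\Pi V\|_{M_*D^{1/2}}+\|\Pi u\|_{L^2(R\le r\le2R)}\bigr).
\end{equation}

\begin{cor}\label{cor:ext}
If the box is elliptic at $R$ and $\gamma_R$ is small enough, depending on $M$,
then
\begin{gather}
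 \|\zeta_R\Pi V\|_{MD^{1/2}}\le C_nh_R^n\|\Pi u\|_{H^{-2}(A_R)}
 \quad\text{for all }n,\label{eq:ext1}\\
 \|\Pi u\|_{H^{-1}}+\lambda\|\Pi u\|+\|k\Pi p\|\lesssim\|\Pi u\|_{L^2(r\le4R)}.
 \label{eq:ext2}
\end{gather}
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:mix} to $\Pi\zeta_RV$. The commutator with $\Pi$ is
absorbed, and the commutator with $\zeta_R$ is bounded by Lemma~\ref{lem:ell}.
This proves \eqref{eq:ext1}. Then \eqref{eq:ext2} follows from \eqref{eq:conv}
and \eqref{eq:p}.
\end{proof}

\subsection{Frequencies without trapped waves}\label{sec34}

We need one more estimate, close to the axis.

\begin{lem}\label{lem:axis}
Let $R\le1$, $b\gtrsim\nu^{1/4}$ and $b\ge C_*(R^2+\beta(R))$, where $C_*$ is a
large constant. Assume that $s\ge b$ in the box for $r\le8R$, or that
$\nu(m-1)^2\ge bR^2$. Then, for some fixed $n_0$,
\[
 \|\Pi u\|_{L^2(r\le4R)}\lesssim h_R^{-n_0}\|\Pi u\|_{H^1(4R\le r\le8R)}
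 +o(1)\|k\Pi p\|.
\]
\end{lem}

\begin{proof}
Write $u$ for $\Pi u$, and test the equation with $T_\zeta u$, where
$\zeta=1-\zeta_{4R}$. The terms supported in $[4R,8R]$ are acceptable. So is
the force \eqref{eq:fPi}, because $\nu^{9/20}=o(b)$. Up to these terms, the
real part gives $\nu\int\zeta|\nabla_yu|^2\lesssim R^2\int\zeta|u|^2$. By
\eqref{eq:ang} this settles the second case. It also bounds the drift in the
imaginary part, which becomes
\[
 \int\zeta s|u|^2\le\Bigl|\int\zeta(2\Omega+W)\Im(u_\theta\bar u_r)\Bigr|
 +CR^2\int\zeta|u|^2 .
\]
We insert $u_\theta=\frac im(ru_r)'-\frac{kr}mu_z$ and integrate by parts. The
first term on the right is then $O(R^2+kR/m)\int\zeta|u|^2$. It is also
$O(1)\int\zeta|u|^2$, and $\min(1,kR/m)\approx\beta(R)$. This settles the first
case.
\end{proof}

Set $r_*=\min(1,\bar k/m)$. The local Richardson number is large for
$r\ll r_*$.

\begin{prop}\label{prop:free}
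Fix $\delta\in(0,1/2)$ and $K\ge1$.\\
1) Let $m\to\infty$. In every time interval of length $1/(2\nu)$, the solution
$u$ is negligible for $c\le\Omega(\delta r_*)$. If $r_*\le\nu^{1/4}$, it is
negligible for all $c$.\\
2) Let $m$ be fixed. Then $u$ is negligible where $k\le K$ and
$\delta\le c\le1-\delta$.
\end{prop}

\begin{proof}
1) Take $R=\delta r_*/100$. Then $mR\gtrsim1$, $\beta(R)\lesssim R^2$ and
$\gamma_R\lesssim1/m$. If $r_*\ge\nu^{1/4}$, we use the box
$c\le\Omega(\delta r_*/4)$, where $s\gtrsim mR^2\gtrsim\nu^{1/4}$ for
$r\le16R$. The cutoff in $c$ varies on the scale $r_*^2\ge\nu^{1/2}$, as
required. If $r_*\le\nu^{1/4}$, we use instead
$\nu m^2/R^2\ge m^2R^2\gtrsim1$. In both cases the box is elliptic at $R$ and
at $4R$, and Lemma~\ref{lem:axis} applies for large $m$. We combine it with
Lemma~\ref{lem:ell} at radius $4R$ and with \eqref{eq:ext2}. Since $h_R\to0$,
we obtain $\|\Pi u\|_{L^2(r\le4R)}\le o(1)\|\Pi u\|_{L^2(r\le4R)}$. This norm
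is therefore negligible, and so is $\Pi u$ by \eqref{eq:ext2}.

2) By compactness it suffices to treat a box in which $(k,c)$ stays within a
small distance $\delta_1$ of a given point $(k_\circ,c_\circ)$, with
$0<c_\circ<1$. Fix $R$ so small that the box is elliptic at $R$ and $4R$, and
that Lemma~\ref{lem:axis} applies. Put
\[
 \cN=\|\Pi u\|_{L^2(r\le4R)}+\|\zeta_R\Pi V\|_{M_*D^{1/2}}.
\]
By \eqref{eq:p} and \eqref{eq:conv}, $\|k\Pi p\|\lesssim\cN$. The last term in
\eqref{eq:mix} is no longer small, but it is compact, because $\gamma/\jt\to0$
as $|r|+|\eta|\to\infty$. Hence Proposition~\ref{prop:mix} and
Lemmas~\ref{lem:ell} and \ref{lem:axis} give
\begin{equation}\label{eq:fred}
 \cN\le C\|\Pi u\|_{H^{-2}(r\le R')},
\end{equation}
with $C$ and $R'$ independent of $\delta_1$.

Let $X$ be the Hilbert space of fields $v$ in the sector $m$ such that
$v\in L^2(r\le4R)$ and $\zeta_Rv\in H(r^{-2}M_*\jt^{-1/2})$. Then
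$\|\Pi u\|_X\lesssim\cN$, and $X\subset H^{-1}_{\rm loc}$. Define
$P_\circ v=(\div v,\curl(isv+\sC v))$, with $(k,c)=(k_\circ,c_\circ)$. This
operator is injective on $X$. Indeed, an element of its kernel is outgoing in
the sense of Lemma~\ref{lem:flux}. Its constant flux
$r^2\Re(v_r\bar v_\theta)$ vanishes, because $v$ is square integrable near the
axis. Hence $v=0$.

A weak compactness argument now provides, for each $\epsilon>0$, constants
$C_\epsilon,R_\epsilon$ such that
\[
 \|v\|_{H^{-2}(r\le R')}\le\epsilon\|v\|_X
 +C_\epsilon\|P_\circ v\|_{H^{-4}(r\le R_\epsilon)},\qquad v\in X.
\]
We apply this to $\Pi u$ at each time. The curl of \eqref{eq:u} shows that
$\|P_\circ\Pi u\|_{H^{-4}(r\le R_\epsilon)}\le C'_\epsilon(\delta_1+o(1))\cN$.
Choosing $\epsilon$ and then $\delta_1$ small, we deduce from \eqref{eq:fred}
that $\cN$ is negligible.
\end{proof}

\section{Wave action estimates}\label{sec4}

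Let $w(r,c)$ be real, and let $(u,f)$ stand for $(\Pi u,f_\Pi)$. We test
\eqref{eq:u} with the divergence-free field $v=T_wu$. Since
$W-2\Omega=rs'/m$, the real part is
\begin{equation}\label{eq:action}
 \Re\int\frac rm(sw)'u_r\bar u_\theta
 +\Re\int\Bigl((\lambda u-2\nu r\partial_ru)\cdot\bar v
 +\nu\nabla_yu:\nabla_y\bar v\Bigr)=\Re\int f\cdot\bar v+E,
\end{equation}
where $E=-\Re\langle isu_z,(k^{-1}wk-w)u_z\rangle$. For $w=1/s$ the first
integral vanishes, which expresses the conservation of wave action. We use two
modifications of this singular weight.

\subsection{Slow waves}\label{sec41}

Here $m$ is fixed. We choose $R_0$ so large that \eqref{eq:ext2} holds with
$R=R_0$ whenever $s\ge m\Omega/2$ on $A_{R_0}$. This is possible because
$\gamma_R\le1/(kR)+1/R^2$. We write $\|\cdot\|_\core$ for the norm of
$L^2(r\le4R_0)$.

\begin{prop}\label{prop:slow}
For every $\epsilon>0$ there is $c_1\in(0,1/10)$ with the following property.
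If $\Pi\prec\Pi'$ are supported in $c\le3c_1$, and their factors $\psi,\psi'$
do not depend on $\nu$, then
\[
 \|\Pi u\|_\core\le\epsilon\|\Pi'u\|_\core,\qquad
 \lambda\|\Pi'u\|+\|k\Pi'p\|\lesssim\|\Pi'u\|_\core .
\]
\end{prop}

\begin{proof}
Let $R\gg R_0$ and $c_1=W(16R)/16$. For $c\le4c_1$ and $r\le16R$ we have
$s\ge m(\Omega-W/4)\ge m\Omega/2$. So the box is elliptic at every radius in
$[R_0,4R]$, and the second claim is \eqref{eq:ext2}. Put $B=\|\Pi'u\|_\core$.
By \eqref{eq:ext2} and Lemma~\ref{lem:ell},
$\|\Pi'u\|_{L^2(r\le8R)}\le C(R)B$. Using also \eqref{eq:ext1}, we get
\begin{equation}\label{eq:small}
 \|\zeta_R\Pi'V\|_{MD^{1/2}}+\|\Pi'u\|_{H^n(R\le r\le8R)}\le C_nh_R^nB
\end{equation}
for all $n$, and for any finite list of weights $M$ provided $R$ is large.

\smallskip\noindent\emph{Step 1: the interior.}
We use \eqref{eq:action} with $w=\zeta/s$, where $\zeta=1-\zeta_{4R}$. For
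$r\le4R$ the map $u\mapsto v$ is a matrix depending smoothly on $y$. As
$r|\Omega'|=2\Omega-W$, its Hermitian part is at least
\[
 \frac1s\Bigl(1-\frac{r|\Omega'|}{2s}\Bigr)
 \ge\frac1s\Bigl(1-\frac{\Omega-W/2}{\Omega-W/4}\Bigr)\gtrsim W .
\]
The drift and the derivatives of this matrix give terms
$C(R)\nu|\nabla u||u|$, which we split by Young's inequality. The force and the
commutators with $k$ and $\lambda$ cost $C(R)\nu B^2$, plus a vanishing
fraction of the dissipation. On $I=[4R,8R]$ we use \eqref{eq:small}. Since
$\nu=o(\lambda)$, we obtain
\begin{equation}\label{eq:int}
 C^{-1}\lambda\|\Pi u\|_\core^2+\cF\le(Ch_R+o(1))\lambda B^2,\qquad
 \cF=\Re\int\frac rm\,\zeta'\,\Pi u_r\overline{\Pi u_\theta},
\end{equation}
with $C$ independent of $R$. As $h_R\lesssim1/R$, it remains to prove
\begin{equation}\label{eq:fluxlow}
 \cF\ge-(Ch_R+o(1))\lambda B^2 .
\end{equation}

\noindent\emph{Step 2: the inviscid exterior problem.}
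Let $\cP_0(k,c)=is\cE+\cB$, extended from $r\ge R$ to the whole line as in
Section~\ref{sec32}. Fix a large integer $J$. Let $M_0$ be the weight
\eqref{eq:M} with $j=0$, $a_+=1$, $a_-=J+2$, and set
$M_l=(r^3\jt)^{-l}M_0$. The operator $\cE$ is invertible because $h$ is small.
Hence $\cP_0$ is invertible for large $\Im c$. By Proposition~\ref{prop:mix}
with $\nu=0$, $\lambda=m\Im c$, and the continuity method, it is invertible for
all $\Im c>0$. Since $S\approx1/(kr^3)$, the same proposition gives
\[
 \|\cP_0^{-1}G\|_{M_{l+1}}\lesssim k\|G\|^*_{M_l},\qquad0\le l\le J,
\]
uniformly in $\Im c>0$. The derivatives of $\cP_0$ in $c$ and $\log k$ have
order $1$. So each derivative of $\cP_0^{-1}$ costs one more step in $l$ and a
factor $k$. In particular $\cP_0^{-1}$ has a limit for real $c$. By taking $J$
large, this limit has as many derivatives as we need, as an operator from level
$2$ to level $J$, with bounds polynomial in $h_R^{-1}$.

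Let $G$ be supported in $[R,2R]$, with $\|G\|^*_{M_0}<\infty$. Then
$\cP_0^{-1}G$ solves the homogeneous inviscid system for $r>2R$. It is tempered
and outgoing, and there is no critical layer in $r\le16R$. By
Lemma~\ref{lem:flux} its velocity satisfies $\Re(u_r\bar u_\theta)\le0$ on $I$.
We regard the integral over $r$ in $\cF$ as a Hermitian form $F(k)$ in $V$.
Since $\zeta'\le0$, we have shown that
\begin{equation}\label{eq:passive}
 (\cP_0^{-1})^*F\,\cP_0^{-1}\ge0\qquad\text{on sources supported in }[R,2R].
\end{equation}
Near $I$ the system is a regular differential equation. So $\cP_0^{-1}G$ and
its derivatives in $c$ and $\log k$ are also bounded in every $H^n(I)$, up to
powers of $h_R^{-1}$.

\smallskip\noindent\emph{Step 3: restoring viscosity and time dependence.}
Let $V_1=\zeta_R\Pi V$ and $G=[\cP_0,\zeta_R]\Pi V$, where now $k=k(t)$ and
$c=\frac im\partial_t$. The operator $\cP-\cP_0$ has order $\lambda r\jt^2$.
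By Lemma~\ref{lem:comm} and \eqref{eq:small},
\[
 \|\cP_0V_1-G\|^*_{M_2}\le C_n\lambda h_R^nB,\qquad
 \|G\|^*_{M_0}+\|V_1\|_{M_0}\le C_nh_R^nB .
\]
Our symbols are smooth functions of $(\nu t,c)$, so the operator-valued
semiclassical calculus applies with parameter $\nu$. Let $\cG$ be the
quantization of $\phi\,\cP_0^{-1}$, where $\phi(\nu t,c)$ is supported in the
box and equals $1$ near the support of $\Pi$. The composition formula gives
$\|V_1-\cG G\|_{M_J}\le C_n\lambda h_R^nB$. Both $V_1$ and $\cG G$ are
$O(h_R^nB)$ in every Sobolev norm on $I$. Hence
\[
 \cF=\langle\cG^*F\cG\,G,G\rangle+O(\lambda h_RB^2).
\]
The principal symbol of $\cG^*F\cG$ is nonnegative by \eqref{eq:passive}. The
sharp G\aa rding inequality states that a nonnegative operator-valued symbol
has a quantization bounded below by $-C\nu$, where $C$ is controlled by
finitely many derivatives of the symbol \cite[Theorem~18.6.14]{Ho}. The powers
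of $h_R^{-1}$ in $C$ are compensated by the bound on $G$. This proves
\eqref{eq:fluxlow}.
\end{proof}

\subsection{Fast waves}\label{sec42}

We now let $m$ be arbitrary, and we regularize $1/|s|$ at the viscous scale:
\[
 \mu=(\nu\bar k^2)^{1/3},\qquad w=(s^4+\mu^4)^{-1/4},\qquad q=\lambda+\mu^3w^2 .
\]
Note that $\mu^3\lesssim\lambda\le q\lesssim\mu\le1/w$, and that
$(sw)'=s'\mu^4w^5$.

\begin{prop}\label{prop:fast}
For every $c_1\in(0,1)$ there exist $K\ge1$ and $\delta>0$ with the following
property. Let $\Pi$ be a cutoff such that either\\
a) $\bar k\le Km$, $r_*\ge\nu^{1/4}$, and $\Pi$ is supported in
$c\ge\Omega(\delta r_*)$; or\\
b) $\bar k\ge Km$, and $\Pi$ is supported in $c\ge c_1$.\\
Let $f_\Pi=f_1+f_2$, where $f_2$ is negligible unless $m$ is fixed. Then
\begin{equation}\label{eq:fast}
 \lambda\|w^{1/2}\Pi u\|^2\lesssim\lambda^{-1}\|w^{1/2}f_1\|^2+\nu^{-1}\|f_2\|^2 .
\end{equation}
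\end{prop}

We again write $(u,f)$ for $(\Pi u,f_\Pi)$, and we view integrals as taken over
$(c,y)$. All the weights $\varpi$ below satisfy
$|\partial_s^j\varpi|\lesssim w^j\varpi$. The Fourier transform of a
coefficient depending on $k(t)$ is concentrated at frequencies $O(\nu)$, and
$\nu w\le\nu/\mu\to0$. By Schur's test, such a coefficient is bounded in our
weighted norms, and it commutes with $\varpi$ up to a relative error
$O(\nu w)$. Pointwise inequalities that involve $k$ are meant in this sense.

Let $\epsilon>0$ be small. In case a) we put $\bar r=\epsilon r_*$. In case b)
we take $\bar r$ large, depending only on $c_1$, and we then choose $K$ large,
depending on $\bar r$ and $\epsilon$. Let $\zeta=1-\zeta_{\bar r}$. In both
cases, on the support of $\zeta$,
\begin{equation}\label{eq:inner}
 W\gtrsim1,\qquad|s'|+|W'|\lesssim\epsilon k,\qquad\frac mk|u|\lesssim|\nabla u|,
 \qquad\frac{|u|}{\bar r}\le C_\epsilon|\nabla u|,\qquad\frac1{\bar r}=o\Bigl(\frac k\mu\Bigr).
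\end{equation}
Here we used \eqref{eq:ang} if $m\ge2$, the bound $|\nabla u|\ge k|u|$ if
$m=1$, and $k/\mu\gtrsim\nu^{-1/3}$. On the support of $\zeta$, implicit
constants do not depend on $\epsilon$ or $K$. We define
\[
 \cD=\int w(\lambda|u|^2+\nu|\nabla_yu|^2),\qquad
 \cS=\int\frac{w\,|f|^2}{\lambda+\zeta^2\mu^3w^2},
\]
and we let $\cD_\zeta$ be the first integral with an extra factor $\zeta^2$.

The next lemma expresses the fact that a wave of small intrinsic frequency $s$
must oscillate rapidly in $r$.

\begin{lem}\label{lem:hardy}
If $\epsilon$ is small enough, then
\[
 \int\zeta^2wq\bigl(|u|^2+w^2|\beta u_r|^2\bigr)\le C\cD_\zeta+o(\cD)+C_\epsilon\cS .
\]
\end{lem}

\begin{proof}
On the support of $\zeta$ we include the drift $2\nu r\partial_ru$ in the
force. This changes $\cS$ by $O(\nu/\lambda)\cD=o(\cD)$.

We first test \eqref{eq:u} with $\curl(i\bar k\varpi u)$, where
$\varpi=\zeta^2w^3$, and take the real part. We have
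\[
 \curl(isu+\sC u)=is\omega-ik\,(Wu_r,\,2\Omega u_\theta,\,Wu_z)
 -is'u_ze_\theta+W'u_re_z+O(\nu k|u|).
\]
By \eqref{eq:inner} the second term dominates the last three, and it produces
$k^2\int\varpi|u|^2$. In the viscous term the contribution with three
derivatives of $u$ is purely imaginary, because $\curl$ is symmetric.
Therefore
\begin{align*}
 k^2\int\varpi|u|^2\lesssim{}&k\int(|s|+\lambda)\varpi|\nabla u||u|
 +k\int|f|\bigl(\varpi|\nabla u|+|\varpi'||u|\bigr)\\
 &+\nu k\int\Bigl((|\varpi'|+\nu kw\varpi)|\nabla u|^2
 +|\nabla_y^2\varpi||u||\nabla u|\Bigr).
\end{align*}
Now $(|s|+\lambda)w\lesssim1$, $\nu k^2w^3\lesssim1$ and
$|\nabla_y^2s|\lesssim m$. Using \eqref{eq:inner} we find
\[
 \nu k|\varpi'|\lesssim(\zeta^2+o(1))w,\qquad
 \nu k|\nabla_y^2\varpi|\lesssim(\zeta+o(1))\zeta kw^2+\zeta^2\frac mkw+o(1)\frac w{\bar r}.
\]
For the force we use $\nu k^2w^5\lesssim w/q$. We multiply by $\nu$ and apply
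Young's inequality, which gives
\begin{equation}\label{eq:h1}
 \int\zeta^2\mu^3w^3|u|^2\le C\cD_\zeta+o(\cD)+C_\epsilon\cS .
\end{equation}
This proves the bound on $\int\zeta^2wq|u|^2$.

Next we test with the divergence-free field $e_b\,\varpi(\beta u_r)$, where now
$\varpi=\zeta^2w^3q$. The matrix $\sC$ produces $\int W\varpi|\beta u_r|^2$.
Incompressibility gives $|\partial_ru_r|\le2\kappa|u|$, and $\beta\kappa=k$. So
the gradient of the test field is $O(k\varpi|u|+|\varpi'||\beta u_r|)$, and
\[
 \int\varpi|\beta u_r|^2\lesssim\int\varpi\bigl(w^{-1}|u|+|f|\bigr)|\beta u_r|
 +\nu\int|\nabla u|\bigl(k\varpi|u|+|\varpi'||\beta u_r|\bigr).
\]
The coefficients satisfy
\[
 \varpi w^{-2}=\zeta^2wq,\quad\varpi\lesssim\frac wq,\quad
 \nu k\varpi\lesssim\zeta^2(\nu w)^{\frac12}(\mu^3w^3)^{\frac12},\quad
 \nu|\varpi'|\lesssim(\zeta+o(1))(\nu w\varpi)^{\frac12}.
\]
We conclude by Young's inequality and \eqref{eq:h1}.
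\end{proof}

\noindent{\bf Proof of Proposition~\ref{prop:fast}.}
In case b) the corrector in \eqref{eq:T} is too large, and we turn it towards
the vertical direction. Let $\vartheta=0$ in case a) and
$\vartheta=1-\zeta_{2\bar r}$ in case b). Let
$\mathbf b=e_\theta-\frac m{kr}e_z$, and recall that $\rho=2\Omega/W\ge1$. We
use the divergence-free test field
\[
 v=T_wu+\vartheta\,\mathbf b\Bigl((\rho-1)\,w\,(\mathbf b\cdot u)-\frac{ir}mw'u_r\Bigr).
\]
Up to commutators with $k$, this is $v=w\mathsf Mu+iw'u_r\mathbf n$, where
\[
 \mathsf M=1+\vartheta(\rho-1)\,\mathbf b\otimes\mathbf b\ge1,\qquad
 \mathbf n=(1-\vartheta)\frac rme_\theta+\frac\vartheta ke_z .
\]
The matrix $\mathsf M$ is smooth in $y$, because $(\rho-1)/r^2$ and
$r\mathbf b$ are. Since $(\rho-1)W=-r\Omega'$, identity \eqref{eq:action} holds
with its first integral replaced by
$\Re\int s'\mu^4w^5u_r\,\mathbf n\cdot\bar u$. The error is now
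$|E|\lesssim\nu\int(w+\vartheta|w'|/k)|u|^2$. Consider the density
\[
 \mathsf e=\Re\bigl(s'\mu^4w^5u_r\,\mathbf n\cdot\bar u+\lambda u\cdot\bar v
 +\nu\nabla_yu:\nabla_y\bar v\bigr).
\]

\noindent\emph{The region $r\le2\bar r$.}
Here $|s'||\mathbf n|\lesssim\epsilon\beta$. In case a) this holds because
$r^2\kappa\le mr+kr^2\lesssim\epsilon k$, and in case b) because
$|s'|\kappa/k\lesssim m$. We also have $|s''|\lesssim\kappa|s'|$ and
$|\partial_ru_r|\le2\kappa|u|$. Setting $Z=|u|+w|\beta u_r|$, we find
\begin{gather*}
 |s'|\mu^4w^5|\mathbf n||u_r||u|\lesssim\epsilon\,wqZ^2,\qquad
 |v-w\mathsf Mu|\lesssim\epsilon\,wZ,\\
 |\nabla_yv-w\mathsf M\nabla_yu|\lesssim\epsilon\,kw^2Z+w|u|.
\end{gather*}
Since $\nu kw^2\lesssim(\nu w)^{1/2}(wq)^{1/2}$, Lemma~\ref{lem:hardy} gives
\[
 \int\zeta^2\mathsf e\ge(1-C\epsilon)\cD_\zeta-o(\cD)-C_\epsilon\cS .
\]
We fix $\epsilon$ so that $C\epsilon\le1/2$. In case b) this determines $K$.

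\smallskip\noindent\emph{The region $r\ge\bar r$.}
We claim that $|s'||\mathbf n|w\le2-\epsilon_1$ for some fixed $\epsilon_1>0$.
In case b) this holds for large $\bar r$, because $w\le2/c_1$ and
$|s'||\mathbf n|\lesssim r|\Omega'|$. In case a) the quantity is at most
\[
 \frac{r|\Omega'(r)|}{m\,(\Omega(\delta r_*)-\Omega(r))}.
\]
From $\Omega=\int_0^1e^{-ar^2}\dd a$ we get $r|\Omega'|<2(1-\Omega)$ for $r>0$.
The claim follows for small $\delta$: directly if $m\ge2$, and because $\bar r$
is bounded below if $m=1$.

Since $\mathbf n\perp e_r$, the Hermitian part of the matrix $u\mapsto v$ is
then at least $\epsilon_1w/2$. This matrix is $O(w)$ and its gradient is
$O(w/r)$. Moreover
\begin{equation}\label{eq:out}
 \nu\int_{r\ge\bar r}w(1+r^{-2})|u|^2=o(\cD).
\end{equation}
This follows from $\nu=o(\lambda)$, together with \eqref{eq:ang} if
$m\to\infty$.

It remains to bound the first term in $\mathsf e$. In case b) it is
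$O(r|\Omega'|c_1^{-3})\lambda w|u|^2$, which is absorbed if $\bar r$ is large.
In case a) it is $O(\mu w)\,(kw)^2\,\nu w|u|^2$. There
$1/w\gtrsim m\min(r,1)^2\gtrsim k\nu^{1/4}$, so that $\mu w=o(1)$ and
$kw\lesssim1+1/r$, and \eqref{eq:out} applies. Altogether
\[
 \int(1-\zeta^2)\,\mathsf e\ge\frac{\epsilon_1}4(\cD-\cD_\zeta)-o(\cD).
\]

\noindent\emph{The remaining terms.}
By Lemma~\ref{lem:hardy} and $\nu=o(\lambda)$, both $E$ and the drift term on
any bounded range of $r$ are $o(\cD+\cS)$. For large $r$ we integrate by parts
in $\nu\Re\int r\partial_ru\cdot w\bar u$, and we use $r^2|w'|/m\lesssim w$ for
the corrector. This again gives $o(\cD)$. Finally
$|\int f\cdot\bar v|\lesssim\cS^{1/2}(\cD+\cS)^{1/2}$. We conclude that
$\cD\lesssim\cS$.

The weight in $\cS$ is at most $w/\lambda$. For fixed $m$ it is also
$O(1/\nu)$, since $w\lesssim1$ wherever $\zeta\ne1$. This proves
\eqref{eq:fast}. \hfill$\Box$

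\subsection{End of the proof of Proposition~\ref{prop:main}}\label{sec43}

Let $(\chi_j)$ be a partition of unity in time, made of translates of one
function supported in an interval of length $1/(4\nu)$. Only $O(|\log\nu|)$ of
them meet the support of $u$. Let $w_j$ be the weight of Section~\ref{sec42} on
the $j$-th interval. Neighbouring weights are comparable, and $w_j\gtrsim1/m$
for $|c|\le20$.

Given $c_1$, choose $\psi_+$ supported in $[c_1,11]$ and $\psi_-$ supported in
$[-11,2c_1]$, with $\psi_++\psi_-=1$ on $[-10,10]$. Set
$\Pi_j^\pm=\psi_\pm(c)\chi_j(t)$ and
\[
 B_+=\max_j\|w_j^{1/2}\Pi_j^+u\|,\qquad B_-=\max_j\|\Pi_j^-u\|_\core .
\]
We split the force \eqref{eq:fPi} associated with $\Pi_j^+$ as $f_1+f_2$, where
$f_1=\chi_j'\sum_i\Pi_i^+u$. Then $\|w_j^{1/2}f_1\|\lesssim\nu B_+$. The rest
$f_2$ consists of commutators with $\psi_+$. Since $u$ is negligible for
$c\ge10$, it only involves the frequencies $c_1\le c\le2c_1$. Hence
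\begin{equation}\label{eq:f2}
 \|f_2\|\lesssim\nu\bigl(\|k\Pi'p\|+\lambda\|\Pi'u\|\bigr)
\end{equation}
for a cutoff $\Pi'$ supported in $c\le3c_1$.

Suppose first that $m\to\infty$, and take $c_1=1/10$. By
Proposition~\ref{prop:free}, both $\Pi_j^-u$ and $f_2$ are negligible. By the
same proposition, $\Pi_j^+u$ is either negligible or equal, up to a negligible
term, to a localization covered by Proposition~\ref{prop:fast}. We get
$B_+^2\lesssim\Lambda^{-2}B_+^2$, so $B_+$ is negligible.

Suppose now that $m$ is fixed. Every cutoff satisfies
$\|\Pi'u\|_\core\le C_0(B_++B_-)$, with $C_0$ independent of $c_1$. We take the
value of $c_1$ given by Proposition~\ref{prop:slow} for $\epsilon=1/(2C_0)$.
Then $B_-\le B_+$, and \eqref{eq:f2} gives $\|f_2\|\lesssim\nu B_+$. If
$\bar k\ge Km$, case b) of Proposition~\ref{prop:fast} applies to $\Pi_j^+u$.
If $\bar k\le Km$, part 2) of Proposition~\ref{prop:free} reduces us to case
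a). Thus $B_+^2\lesssim\Lambda^{-1}B_+^2$. So $B_+$ and $B_-$ are negligible,
and by \eqref{eq:ext2} so is $\Pi_j^-u$.

All these estimates are uniform in $j$. In both cases $u$ is therefore
negligible, which contradicts $\|u\|\gtrsim\nu$. \hfill$\Box$

\section{Appendix: the flux through a critical layer}\label{sec5}

We fix $m\ge1$, $k>0$ and a real number $c<1$. Let $r_c=\Omega^{-1}(c)$ if
$c>0$, and $r_c=\infty$ otherwise. A distribution $u$ is \emph{outgoing} if,
after localization near $r_c$, the function $\eta^2\hat u_r(\eta)$ is square
integrable on $\eta<0$. There is no condition when $c\le0$. The local
Richardson number is
\[
 {\rm Ri}(r)=\frac{k^2}{m^2}\,\frac{2\Omega W}{\Omega'^2}.
\]
For the profile \eqref{eq:LO} it satisfies ${\rm Ri}'<0$, see
\cite[Section~6.7]{GS1}. The following lemma is a signed form of the critical
layer analysis in \cite{Mi,GS1}.

\begin{lem}\label{lem:flux}
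Let $0\le R<r_c$, and let $u$ be a distribution solution of
$isu+\sC u+\nabla p=0$, $\div u=0$ on $r>R$. Assume that $u$ is outgoing and
tempered at infinity. Then $r^2\Re(u_r\bar u_\theta)$ is a nonpositive constant
on $(R,r_c)$. If $c>0$, this constant vanishes only when $u=0$.
\end{lem}

\begin{proof}
Put $\phi=ru_r$, $a=rh^2$ and $g=\Omega'/(\Omega-c)$. Eliminating $u_b$ from
\eqref{eq:red} gives
\begin{equation}\label{eq:ode}
 (a\phi')'=\Bigl(\frac1r-a\,{\rm Ri}\,g^2+\frac{(h^2W)'}{\Omega-c}\Bigr)\phi .
\end{equation}
After multiplication by $s^2$, this holds across $r_c$ in the sense of
distributions. Away from $r_c$ we have $\Re(u_r\bar u_b)=0$. Therefore
$r^2\Re(u_r\bar u_\theta)=-ma\Im(\bar\phi\phi')$, which is locally constant.
The last two coefficients in \eqref{eq:ode} decay like a Gaussian. So, near
infinity, $\phi$ is a multiple of the real solution that decays exponentially.
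This proves the lemma for $c\le0$.

Let $c>0$ and $x=r-r_c$. The point $x=0$ is regular singular, with exponents
$d_\pm$ given by $d(1-d)={\rm Ri}(r_c)$. Their real parts lie in $(0,1)$, so no
solution is supported at $x=0$. The distribution solutions near $r_c$ are thus
spanned by the boundary values at $x\pm i0$ of the two Frobenius solutions. A
nonzero combination of the boundary values at $x-i0$ is not in $H^2$, and its
singularity lies in $\eta<0$. Hence an outgoing solution is obtained for $x<0$
by analytic continuation through $\Im x>0$. If $\phi=0$ for $x>0$, then
$\phi=0$ everywhere, and $u=0$ by \eqref{eq:red}. Otherwise we normalize $\phi$
to be real for $x>0$. Setting $x=e^{i\pi}|x|$, we compute the limit of
$\Im(\bar\phi\phi')$ as $x\to0^-$:
\[
\begin{array}{lll}
 \text{case}&\text{leading terms of }\phi&\text{limit}\\[1mm]
 d_\pm=\frac12\pm i\varsigma,\ \varsigma>0&Ax^{d_+}+\bar Ax^{d_-}
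 &2\varsigma\sinh(2\pi\varsigma)\,|A|^2\\[1mm]
 d_\pm=\frac12&x^{1/2}(A+B\log x)&\pi B^2\\[1mm]
 d_\pm=\frac12\pm\varsigma,\ 0<\varsigma<\frac12\quad&A_+x^{d_+}+A_-x^{d_-}\quad
 &-2\varsigma\sin(2\pi\varsigma)\,A_+A_-
\end{array}
\]
It remains to show that $B\ne0$ in the second case and $A_+A_-<0$ in the third.

In these cases ${\rm Ri}<1/4$ for $r>r_c$, and
$d(r)=\frac12-(\frac14-{\rm Ri}(r))^{1/2}$ is decreasing there. By
\eqref{eq:ode}, the function $G=a\phi(\phi'-dg\phi)$ satisfies
\[
 G'=a(\phi'-dg\phi)^2
 +\Bigl(\frac1r+\frac{\bigl(h^2\,[(1-d)W+2d\Omega]\bigr)'}{\Omega-c}\Bigr)\phi^2 .
\]
The functions $h,W,\Omega,d$ decrease, and $W<2\Omega$. So the numerator in the
last fraction is negative, as is the denominator. Thus $G$ increases strictly
to $G(\infty)=0$, and its limit at $r_c$ is negative. In the third case that
limit is $2\varsigma\,a(r_c)A_+A_-$. In the second case it would be zero if $B$
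vanished. This completes the proof.
\end{proof}

\end{document}
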